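\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Climbing to a Local Maximum of a Quadratic Boolean Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many improving steps can it take to reach a local maximum of a quadratic function on $\{0,1\}^n$, once its coefficients have been slightly perturbed? The answer is conjectured to be polynomial in $n$, and the best general bound known to us is $n^{O(\sqrt{\log n})}$. We prove a bound of $n^{O(1)}D^{O(\log\log n)}$ when each variable interacts with at most $D$ others. This is always at most $n^{O(\log\log n)}$, and it proves the conjecture for $D\le n^{1/\log\log n}$. The proof is an entropy argument in which the same random coefficient can be used many times.
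\end{abstract}

\section{Introduction}

Let $G$ be a graph on $[n]=\{1,\ldots,n\}$, where $n\ge3$, with all degrees at most $D$, where $2\le D\le n$. We consider quadratic functions
$$\Theta(x)=\sum_{uv\in E(G)}X_{uv}x_ux_v+\sum_{v\in[n]}h_vx_v$$
on the cube $Q_n=\{0,1\}^n$. An \textit{ascent} is a path in $Q_n$ along which $\Theta$ strictly increases. An ascent can be continued unless it has reached a local maximum.

Spink \cite{spink}, proving a conjecture of Holzman, showed that $\Theta$ has at most $\binom n{\lfloor n/2\rfloor}$ strict local maxima. Our subject is how long it takes to reach one. Sch\"affer and Yannakakis \cite{SY} showed that finding a local maximum is PLS-complete, and that every ascent from a given point to a local maximum may be exponentially long. In practice, however, ascents are short. The explanation proposed for this is smoothed analysis \cite{ST}. One fixes $G$, and takes the weights $X_{uv}$ to be independent random variables in $[-1,1]$, each with an arbitrary density bounded by $\phi$. The conjecture, usually stated for the FLIP algorithm for Max-Cut, is that all ascents then have length polynomial in $n$ and $\phi$ (see \cite{ET,ABPW,CGVYZ}).

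The conjecture was proved for $D=O(\log n)$ by Els\"asser and Tscheuschner \cite{ET}, and for complete graphs by Angel, Bubeck, Peres and Wei \cite{ABPW} (see also \cite{BCC}). Schwartzman \cite{schw} proved it for graphs of arboricity $O(\log^{1-c}n)$, for any $c>0$. For arbitrary graphs, Etscheid and R\"oglin \cite{ER} obtained the bound $\phi n^{O(\log n)}$. Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang \cite{CGVYZ} improved this to $\phi n^{O(\sqrt{\log n})}$, which is the best general bound that we know of. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\ell$ be the greatest length of an ascent, over all starting points and all choices of the linear coefficients $h_v$. Then
$$\E\,\ell\le\phi\, n^{C}D^{C\log\log n},\qquad\text{and}\qquad \P(\ell>t)\le\frac{\phi\, n^{C}D^{C\log\log n}}{t}\quad\text{for all }t>0.$$
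\end{theorem}

The FLIP algorithm starts from any cut of a weighted graph and moves one vertex at a time, so as to increase the weight of the cut, for as long as it can.

\begin{corollary}\label{flip}
On every graph, with any starting cut and any rule for choosing moves, FLIP stops after $\phi n^{O(\log\log n)}$ moves in expectation. If all degrees are at most $n^{1/\log\log n}$, it stops after $\phi n^{O(1)}$ moves in expectation.
\end{corollary}

\begin{proof}
Half the weight of the cut $x$ is $\sum_{uv}(-X_{uv})x_ux_v+\sum_vh_vx_v$, where $h_v=\frac12\sum_uX_{uv}$. Theorem \ref{main} allows $h_v$ to depend on the weights, so it applies.
\end{proof}

[We do not prove the conjecture for all graphs: a factor $\log\log n$ remains in the exponent when the degrees are large. If three vertices may be moved at once, the corresponding conjecture is false, by a construction of Michel and Scott \cite{MS}.]

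Let $L=2^H$ be the least power of two with $L\ge2n$. A \textit{walk} is a sequence $x^0,\ldots,x^L$ in $Q_n$ in which each step $t\in[L]$ flips one coordinate $v_t$. A \textit{return} of $v$ is an interval $[s,t]\subseteq[L]$ such that $s<t$ are consecutive flips of $v$. The \textit{form} of this return is the linear form
$$Z(X)=\sum_{u:\,uv\in E(G)}(x^s_u-x^t_u)X_{uv}.$$
A walk is \textit{$\eps$-flat} if the form of every return is not identically zero and satisfies $|Z(X)|\le\eps$. Theorem \ref{main} will follow quickly from the next result.

\begin{theorem}\label{flat}
There is an absolute constant $C$ such that, for every $\eps>0$, the probability that some walk is $\eps$-flat is at most $\eps\phi\, n^CD^{C\log\log n}$.
\end{theorem}

The use of returns is due to Etscheid and R\"oglin \cite{ER}. The method of \cite{ER,CGVYZ} is to find a stretch of the walk whose forms have large rank compared with its length, and then to take a union bound over all such stretches. A form that is repeated contributes to the rank only once. We instead assemble the walk from short stretches and keep track of an entropy, conditioned on the weights that each stretch has already used. Two stretches that use the same weights can be joined at little cost, and both keep their savings. In this way a fraction $\Omega(1/\log\log n)$ of all the returns can be made to count, whatever their rank.

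In the last section we extend Theorem \ref{main} to variables with more than two values, which covers Max-$q$-Cut and network coordination games. No results from the literature are needed in the proofs. Logarithms are natural unless a base is shown.

\section{Proof}

Throughout we put $T=\lfloor\log_2H\rfloor+1$. Note that $L<4n$, $H=O(\log n)$ and $T=O(1+\log\log n)$.

\subsection{Proof that Theorem \ref{flat} implies Theorem \ref{main}}

Let $0<\eps\le1$, and suppose that no walk is $\eps$-flat. We claim that any $L$ consecutive steps of an ascent increase $\Theta$ by more than $\eps$. Indeed, if $[s,t]$ is a return of $v$, then steps $s$ and $t$ move $x_v$ in opposite directions. So $h_v$ cancels from the sum of their gains, and this sum is $\pm Z(X)$. If the $L$ steps gained at most $\eps$ in total, we would have $0<|Z(X)|\le\eps$ for every return, and these steps would form an $\eps$-flat walk.

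A vertex with $|h_v|>n$ can flip in only one direction, and so it flips at most once. The flips of such vertices cut an ascent into at most $n+1$ pieces. On each piece $\Theta$ increases by at most $\binom n2+n^2\le2n^2$, so each piece has at most $L(2n^2/\eps+1)\le12n^3/\eps$ steps. Hence $\ell\le17n^4/\eps$.

Taking $\eps=17n^4/t$ in Theorem \ref{flat} gives the tail bound for $t\ge17n^4$, with a larger $C$. For smaller $t$ the bound is trivial, since $\phi\ge1/2$. As $\ell<2^n$, summing the tail bound gives the bound on $\E\,\ell$, after a further increase in $C$. \qed

\subsection{Separating the returns}

A \textit{splitting tree} is a binary tree of intervals with root $[L]$, whose leaves are single points, and in which every other interval $I$ is the disjoint union of a left child $I'$ and a right child $I''$. The \textit{home} of a return is the smallest interval of the tree that contains it. A set $R$ of returns is \textit{separated} if the home of each member of $R$ contains no other member of $R$ belonging to the same vertex. Every subset of a separated set is separated.

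The next lemma says that one of a few fixed trees separates many returns. The idea of sorting returns by the lengths of the neighbouring returns also appears in \cite{CGVYZ}.

\begin{lemma}\label{trees}
There is a family of at most $9H$ splitting trees, each satisfying $\sum_I|I'|\le LH$, with the following property. Suppose that for each vertex $v$ we are given an increasing sequence in $[L]$, and call the intervals between consecutive terms the returns of $v$. Let $N$ be the total number of returns. Then, possibly after the reflection $t\mapsto L+1-t$, some tree in the family has a separated set of at least $N/(26T)$ returns.
\end{lemma}

\begin{proof}
The \textit{dyadic intervals of level $k$}, for $0\le k\le H$, are the blocks of the partition of $[L]$ into intervals of length $2^k$. Given integers $0\le r<g$, we define a tree $\cT_{g,r}$. Its \textit{grid levels} are $0$, $H$, and those $k$ between them with $k\equiv r\pmod g$. A dyadic interval $J$ at a positive grid level is a union of dyadic intervals $J_1,\ldots,J_m$ at the next grid level down, listed from left to right. We call these the \textit{atoms} of $J$. For each $i<m$ we split $J_i\cup\cdots\cup J_m$ into $J_i$ and $J_{i+1}\cup\cdots\cup J_m$.

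Every left child is an atom, so $\sum_I|I'|\le LH$. Our family consists of the dyadic tree $\cT_{1,0}$, together with the trees $\cT_{g,r}$ for $g=2^{j+2}$ and $0\le j<T$. It has at most $1+4\cdot2^T\le9H$ members.

The \textit{level} $\lambda(\alpha)\ge1$ of a return $\alpha$ is the least level of a dyadic interval containing it. Adjacent returns of a vertex have different levels. Otherwise both would contain the two central points of the same dyadic interval, whereas they have only one point in common.

Call a return \textit{minimal} if its level is less than that of each adjacent return of the same vertex, and let $M$ be the number of minimal returns. The minimal returns are separated in the dyadic tree, since an interval containing $\alpha$ and another return of the same vertex contains a return adjacent to $\alpha$. So we may assume that $M<N/(26T)$.

Every vertex that has a return has a minimal one, so there are at least $N-M$ adjacent pairs of returns. Reflection preserves levels, so we may assume that the level increases in at least half of these pairs. Then for some $0\le j<T$ there are at least $(N-M)/(2T)$ pairs in which it increases by an amount in $[2^j,2^{j+1})$. Put $g=2^{j+2}$. Given $r$, call the sets $(k-g,k]$ with $k\equiv r\pmod g$ \textit{bands}. For each of our pairs, the two levels lie in the same band for at least half of the $g$ choices of $r$. Fix an $r$ for which this happens for at least $(N-M)/(4T)$ pairs, and call the later return of each such pair a \textit{candidate}.

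A \textit{run} is a maximal sequence of two or more consecutive returns of one vertex with increasing levels. Each run begins with a minimal return, so there are at most $M$ runs. Each candidate lies in a run, and its level exceeds that of its predecessor by at least $g/4$. So a run has at most three candidates in any band. From each run, select one candidate in each band that has one, except in the band containing the level of the last member of the run. The number selected is at least
$$\frac{N-M}{12T}-M\ \ge\ \frac N{12T}-\frac{13M}{12}\ \ge\ \frac N{24T}.$$

It remains to check that the selected returns are separated in $\cT_{g,r}$. Let $\alpha=[s,t]$ be selected, with level in the band $(k-g,k]$. Some later member of its run has level greater than $k$. Thus $k<H$, and $k$ is a grid level. Let $J$ be the dyadic interval of level $k$ containing $\alpha$. The atoms of $J$ have level $\max(k-g,0)<\lambda(\alpha)$, so the home of $\alpha$ consists of the atom containing $s$ and all later atoms of $J$.

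The predecessor of $\alpha$ ends at $s$ and has its level in the same band, so it is not contained in an atom. It therefore begins before the home of $\alpha$, as do all earlier returns of this vertex. Next let $\gamma$ be the first member of the run with level greater than $k$. Then $\gamma$ ends after $J$ does, and so do all later returns of this vertex. The returns between $\alpha$ and $\gamma$ lie in the same run and band as $\alpha$, and so they are not selected.
\end{proof}

\subsection{An entropy for records}

Let $X=(X_v)_{v\in S}$ be a finite family of independent random vectors, and write $X_O=(X_v)_{v\in O}$ for $O\subseteq S$. Let $\cE$ be an event depending on $X$, of probability $\delta>0$. We write $\P^*$ and $\E^*$ for probability and expectation conditional on $\cE$.

A \textit{record} is a random variable $A$, defined on $\cE$ and taking finitely many values, together with a rule that assigns to each value $a$ a set $O(a)\subseteq S$. We call $O(A)$ the set of \textit{observers} of the record. Define
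$$p_A(a)=\frac1\delta\,\P\big(\cE\cap\{A=a\}\ \big|\ X_{O(a)}\big),\qquad\psi(A)=-\E^*\log p_A(A).$$
Thus $p_A(a)$ is a function of $X_{O(a)}$. The variable $\log p_A(A)$ is integrable, since $p\log p$ is bounded for $0\le p\le1/\delta$.

One can think of $\psi(A)$ as the cost of describing $A$ to somebody who knows $X_v$ for the observers $v$. The important point is that the set of observers depends on the value being described. The rules we need all come from Gibbs' inequality, and (iv) adapts the usual proof that entropy is submodular.

\begin{lemma}\label{rules}
Let $A$ and $B$ be records.
\begin{enumerate}[(i)]
\item We have $\psi(A)\ge-\log(1/\delta)$. A constant record with no observers has $\psi=0$.
\item (Forgetting.) If $B$ is a function of $A$ and $O(B)=O(A)$, then $\psi(B)\le\psi(A)$.
\item (Appending.) Let $B=(A,Y)$ and $O(B)=O(A)$. If $\kappa(a,y)\ge0$ are constants with $\sum_y\kappa(a,y)\le1$ for each $a$, then $\psi(B)\le\psi(A)-\E^*\log\kappa(A,Y)$.
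\item (Joining.) Suppose that $Y=O(A)\cap O(B)$ is a function of $A$ alone, and also a function of $B$ alone. Then the record $(A,B)$, with observers $O(A)\cup O(B)$, satisfies
$$\psi(A,B)\le\psi(A)+\psi(B)+\P^*(Y\ne\emptyset)\log(1/\delta).$$
\item (Saving.) Let $B$ be the same random variable as $A$, but with observers $O(a)\cup U(a)$, where $U(a)\cap O(a)=\emptyset$. Let $\eta>0$. Suppose that for each $a$ the event $\cE\cap\{A=a\}$ is contained in an event $F_a$ that depends only on $X_{U(a)}$ and has probability at most $\eta^{|U(a)|}$. Then $\psi(B)\le\psi(A)+\E^*|U(A)|\log\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $p_A\le1/\delta$, and (ii) holds because $p_B(B)\ge p_A(A)$.

Suppose that, for each value $a$ of a record $A$, we have a nonnegative function $f(a)$ of $X_{O(a)}$, and that $\sum_a\E f(a)\le1$. Conditioning on $X_{O(a)}$ in the term indexed by $a$ gives
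$$\E^*\frac{f(A)}{p_A(A)}=\sum_a\E\big[f(a)\mathbf 1_{\{p_A(a)>0\}}\big]\le1.$$
Hence, by Jensen's inequality,
\begin{equation}\label{gibbs}
\psi(A)\le-\E^*\log f(A).
\end{equation}
Note also that $\sum_a\E p_A(a)=1$. For (iii), apply \eqref{gibbs} to $B$ with $f(a,y)=p_A(a)\kappa(a,y)$. For (v), apply it to $B$ with $f(a)=p_A(a)\mathbf 1_{F_a}\eta^{-|U(a)|}$, using the independence of $p_A(a)$ and $F_a$.

For (iv), regard $Y$ as a record with $O(y)=y$. Write $y(a)$ and $y(b)$ for the values of $Y$ determined by $a$ and by $b$. For each value $(a,b)$ of $(A,B)$ we have $y(a)=y(b)=O(a)\cap O(b)$. Calling this set $y$, we put
$$f(a,b)=\frac{p_A(a)\,p_B(b)}{p_Y(y)},$$
with $f(a,b)=0$ where $p_Y(y)=0$. Given $X_y$, the two factors in the numerator are independent. Also, since $y(a)\subseteq O(a)$, we have
$$\sum_{a:\,y(a)=y}\E\big[p_A(a)\mid X_y\big]=p_Y(y),$$
and the same holds for $B$. Therefore $\sum_{(a,b)}\E f(a,b)\le\sum_y\E p_Y(y)=1$, and \eqref{gibbs} gives
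$$\psi(A,B)\le\psi(A)+\psi(B)+\E^*\log p_Y(Y).$$
Finally, $p_Y(y)\le1/\delta$ for every $y$, and $p_Y(\emptyset)=\P^*(Y=\emptyset)\le1$.
\end{proof}

We shall append two kinds of data. The first is a subset $Y\subseteq[n]$. For this we use the weights $e^{-1}n^{-|Y|}$, whose sum is at most $1$, so the cost is $1+|Y|\log n$.

The second is part of a walk. Take an alphabet with $\sigma\ge1$ letters for each vertex of $G$. Two letters are \textit{linked} if their vertices are equal or adjacent. Two words have the same \textit{trace} if one can be obtained from the other by repeatedly swapping neighbouring letters that are not linked. Traces can be concatenated, and a trace determines the relative order of any two linked occurrences of letters. An occurrence of a letter is \textit{initial} if it is linked to no earlier one. Put $W=\sigma(D+1)H$.

\begin{lemma}\label{code}
For each $V\subseteq[n]$ there are nonnegative weights $\kappa_V$ on traces, of total at most $1$, with the following property. If $w$ is a word of length $m$ whose initial letters all have their vertices in $V$, then the trace $\tau$ of $w$ satisfies
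$$-\log\kappa_V(\tau)\le m\log W+\frac2H\Big(\frac{|V|}{D+1}+m\Big).$$
\end{lemma}

\begin{proof}
We use the normal form of Cartier and Foata \cite{CF}. The \textit{height} of an occurrence in $w$ is the greatest length of a subsequence that ends with it and in which consecutive letters are linked. Let $\Phi_i$ be the set of letters at height $i$. No two occurrences of the same height are linked, and $w$ has the same trace as $\Phi_1\Phi_2\cdots$, with each layer written in any order. The letters of $\Phi_1$ have their vertices in $V$, and each letter of $\Phi_{i+1}$ is linked to a letter of $\Phi_i$.

Now generate layers at random. Put each letter with vertex in $V$ into the first layer with probability $1/W$, independently. Put each letter linked to a member of the $i$th layer into the next layer with probability $1/W$, again independently. Stop at the first empty layer, and write down the layers in turn, each in a fixed order. Let $\kappa_V(\tau)$ be the probability that the process stops and that the resulting word has trace $\tau$.

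Producing the layers of $w$ requires $m$ specified successes and at most $\sigma|V|+\sigma(D+1)m$ specified failures. Since $1-1/W\ge e^{-2/W}$, the bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{flat}}

We first arrange for different vertices to have independent weights. Given $S\subseteq[n]$, call a return of $v$ \textit{exposed} if $v\in S$ and its form has a nonzero coefficient on some edge $uv$ with $u\notin S$. For a tree $\cT$ from Lemma \ref{trees}, let $\cE(\cT,S)$ be the event that some $\eps$-flat walk has a set of at least $L/(416T)$ exposed returns that is separated in $\cT$.

Every walk has at least $L-n\ge L/2$ returns, and the reverse of an $\eps$-flat walk is $\eps$-flat. So if an $\eps$-flat walk exists, then by Lemma \ref{trees} there is one with a separated set of at least $L/(52T)$ returns, in one of at most $9H$ trees. If $S$ is uniformly random, each of these returns is exposed with probability at least $1/4$. Hence, with probability at least $1/7$, at least an eighth of them are exposed. It follows that
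\begin{equation}\label{reduce}
\P(\text{some walk is $\eps$-flat})\le63H\max_{\cT,S}\P\big(\cE(\cT,S)\big).
\end{equation}

Fix $\cT$ and $S$. Fix also the weights of all edges that do not join $S$ to its complement. The remaining weights form independent vectors $X_v=(X_{uv})_{u\notin S,\ uv\in E(G)}$, for $v\in S$. Let $\delta$ be the probability of $\cE=\cE(\cT,S)$ over these vectors, and assume that $\delta>0$.

The form of an exposed return of $v$ is now a constant plus a nonzero integer combination of the coordinates of $X_v$. So, for any fixed such form, the event $|Z(X)|\le\eps$ depends only on $X_v$ and has probability at most
$$\eta=2\eps\phi.$$

\medskip\noindent\textit{The records.}
On $\cE$, choose a walk and a set $R$ of returns as in the definition of $\cE$, by taking the first suitable pair in some fixed order. Write the walk as a word $w$ of length $L$. Its letter at position $t$ gives the vertex $v_t$, the direction of the flip, and a mark saying whether $t$ is the left end of a member of $R$. Thus $\sigma=4$. Two positions are linked if their letters are.

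Let $I$ be an interval of $\cT$. Define $K_I$ to be the smallest subset of $I$ with these two properties:
\begin{enumerate}[(a)]
\item it contains the left end of each member of $R$ that lies inside $I$;
\item if it contains $s$, then it contains every later position of $I$ that is linked to $s$.
\end{enumerate}
Equivalently, $K_I$ consists of the positions in $I$ that can be reached from one of these left ends by an increasing chain of linked positions. Let $A_I$ be the trace of the subword $w|K_I$. Let $O_I$ be the set of vertices having a member of $R$ inside $I$.

By (a) and (b), a vertex is in $O_I$ exactly when $A_I$ has a marked letter of that vertex followed by another letter of the same vertex. So $O_I$ is a function of $A_I$, and we regard $A_I$ as a record with observers $O_I$.

Moreover, $A_I$ determines the form of each member $[s,t]$ of $R$ inside $I$. Indeed, if it is a return of $v$, then every flip of a neighbour of $v$ between $s$ and $t$ lies in $K_I$. The trace shows which flips these are and their directions, and so it gives each coefficient $x^s_u-x^t_u$.

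If $I$ is a leaf, then $A_I$ is empty and $\psi(A_I)=0$.

\medskip\noindent\textit{One step up the tree.}
Let $I$ have children $I'$ and $I''$. Put $Y_I=O_{I'}\cap O_{I''}$, and let $U_I$ be the set of vertices having a member of $R$ whose home is $I$. As $R$ is separated, each $v\in U_I$ has exactly one member of $R$ inside $I$. Hence $O_I$ is the disjoint union of $O_{I'}\cup O_{I''}$ and $U_I$. Put
$$N'=(K_I\cap I')\setminus K_{I'},\qquad N''=(K_I\cap I'')\setminus K_{I''},\qquad m_I=|N'|+|N''|.$$
We need three observations.

First, by (b), no position of $K_{I'}$ is linked to a later position of $N'$, and similarly in $I''$. So $A_I$ is the concatenation, in order, of the traces of
$$w|N',\qquad w|K_{I'},\qquad w|N'',\qquad w|K_{I''}.$$

Second, the initial letters of $w|N'$ have their vertices in $U_I$. To see this, take $t\in N'$ and a chain leading to $t$ from the left end $s$ of a member of $R$ inside $I$. The chain lies in $I'$, and it avoids $K_{I'}$ because $t\notin K_{I'}$. So it lies in $N'$. In particular $s\notin K_{I'}$, so the return beginning at $s$ has home $I$. If $t$ is initial in $N'$, then $t=s$.

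Third, let $V$ be the set of vertices equal or adjacent to a vertex occurring in $w|(K_I\cap I')$, so that $|V|\le(D+1)|I'|$. Then the initial letters of $w|N''$ have their vertices in $V$. Indeed, a chain leading to $t\in N''$ avoids $K_{I''}$, so it cannot begin in $I''$. The position before $t$ in the chain therefore lies either in $N''$ or in $K_I\cap I'$.

We now pass from $A_{I'}$ and $A_{I''}$ to $A_I$ by the following applications of Lemma \ref{rules}.
\begin{enumerate}
\item Append $Y_I$ to each of the two records. The total cost is $2+2|Y_I|\log n$.
\item Join them. This is now permitted, and it costs at most $\P^*(Y_I\ne\emptyset)\log(1/\delta)$.
\item Append $U_I$, at cost $1+|U_I|\log n$.
\item Append the trace of $w|N'$ using $\kappa_{U_I}$. The record now determines $V$, so we may append the trace of $w|N''$ using $\kappa_V$. By Lemma \ref{code} the total cost is at most $m_I\log W+2(|U_I|+|I'|+m_I)/H$.
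\item Add $U_I$ to the observers. The record determines $A_I$, and hence the form $Z_v$ of the member of $R$ inside $I$ belonging to each $v\in U_I$. On $\cE$ we have $|Z_v(X)|\le\eps$ for all these $v$. For a fixed value of the record, these conditions depend only on $X_{U_I}$ and hold with probability at most $\eta^{|U_I|}$. So this step contributes $|U_I|\log\eta$.
\item The observers are now $O_I$. Forget everything except $A_I$.
\end{enumerate}
Altogether,
\begin{multline}\label{step}
\psi(A_I)\le\psi(A_{I'})+\psi(A_{I''})+\E^*\Big[|Y_I|\log\frac1\delta+|U_I|\log\eta+\big(2|Y_I|+|U_I|\big)\log n\\
+3+m_I\log W+\frac2H\big(|U_I|+|I'|+m_I\big)\Big].
\end{multline}

\medskip\noindent\textit{Summing over the tree.}
There are $L-1$ intervals that are not leaves. Each member of $R$ has one home, so $\sum_I|U_I|=|R|\le L$. Summing the identity $|O_I|=|O_{I'}|+|O_{I''}|-|Y_I|+|U_I|$ gives
$$\sum_I|Y_I|=|R|-|O_{[L]}|\le|R|-1.$$
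The sets $K_I$ grow as we go up the tree, so each position is counted in at most one $m_I$, and $\sum_Im_I\le L$. Lastly, $\sum_I|I'|\le LH$.

Put $\rho=\E^*|R|$, so that $\rho\ge L/(416T)$. Summing \eqref{step}, and using Lemma \ref{rules}(i) at the root, we obtain
$$-\log\frac1\delta\ \le\ \psi(A_{[L]})\ \le\ (\rho-1)\log\frac1\delta+\rho\log\eta+3\rho\log n+L(9+\log W).$$
Rearranging and dividing by $\rho$ gives
$$\delta\le\eta\,n^3\,(e^9W)^{416T}.$$
This bound does not depend on the weights that we fixed, so it also bounds $\P(\cE(\cT,S))$. By \eqref{reduce}, the probability that some walk is $\eps$-flat is at most
$$126H\,\eps\phi\,n^3\big(4e^9(D+1)H\big)^{416T}.$$
We have $T=O(1+\log\log n)$, $2\le D\le n$ and $H^T=n^{O(1)}$, so this is at most $\eps\phi\,n^CD^{C\log\log n}$ for an absolute constant $C$. \qed

\medskip
The factor $T$ in the exponent came only from Lemma \ref{trees}, where we kept a single class of increases in level. We do not know whether it can be removed from Theorem \ref{main}.

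\section{Variables with more than two values}

Fix $q\ge2$. Suppose that we have $m\ge1$ \textit{terms} $e$, each attached to an edge $u_ev_e$ of $G$, with several terms allowed on one edge. Consider the function on $[q]^n$ given by
$$\Theta(x)=\sum_eX_e\,g_e(x_{u_e},x_{v_e})+\sum_vh_v(x_v).$$
Here the functions $g_e:[q]^2\to\{0,1\}$ are fixed, the functions $h_v:[q]\to[-1,1]$ are arbitrary, and the $X_e$ are independent random variables in $[-1,1]$ with densities at most $\phi$. A step now changes the value of one coordinate.

Taking $g_e(a,b)=\mathbf 1_{a\ne b}$ gives Max-$q$-Cut. Taking the $q^2$ indicator functions of single pairs on each edge gives the potential of a network coordination game, whose ascents are the sequences of better responses. For these two problems on arbitrary graphs, bounds of the form $n^{O(\log n)}$ were obtained in \cite{BCC} and \cite{BKM} respectively. We describe the changes that our argument needs.

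Let $L=2^H$ be the least power of two with $L\ge2qn$. A \textit{cycle} of $v$ is a nonempty sequence of consecutive moves of $v$ that brings $x_v$ back to its earlier value; other vertices may move in between. The function $h_v$ cancels from the sum of the gains of these moves. What remains is an integer linear form in the weights of the terms at $v$, which we call the form of the cycle.

If a neighbour $u$ does not move during the cycle, then the coefficients of the terms on $uv$ telescope to zero. If $u$ does move, then the old and new values in its moves give $x_u$ throughout the cycle. So the form is determined by the moves of $v$ and its neighbours during the cycle, together with the order of linked moves.

Call a walk of length $L$ \textit{$\eps$-flat} if the form of every cycle is not identically zero and has absolute value at most $\eps$ at $X$. This property is preserved by reversal. It holds for any $L$ steps of an ascent that gain at most $\eps$ in total.

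A \textit{return} of $v$ is now an interval that begins and ends with moves of $v$ and contains exactly $q$ of them. These moves pass through $q+1$ values, so they include a cycle. We give the return the form of the cycle in it that ends first. Apply Lemma \ref{trees} to the sequences formed by every $(q-1)$th move of each vertex. These give at least $L/(q-1)-n\ge L/(2q)$ returns, so the threshold $L/(416T)$ becomes $L/(416qT)$.

The vector $X_v$ now consists of the weights of the terms joining $v$ to the complement of $S$, and a return of $v\in S$ is exposed if its form involves one of these weights. A letter gives a vertex, its old and new values, and a mark, so we may take $\sigma=2q^2$. A vertex lies in $O_I$ exactly when $A_I$ has a marked letter of that vertex followed by at least $q-1$ more of its letters. By the description of the forms above, $A_I$ again determines the form of each member of $R$ inside $I$.

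The rest of the proof of Theorem \ref{flat} is unchanged. It shows that an $\eps$-flat walk exists with probability at most
$$126H\,\eps\phi\,n^3\big(2e^9q^2(D+1)H\big)^{416qT}.$$
Since $\Theta$ varies by at most $m+2n$, if there is no $\eps$-flat walk then every ascent has at most $L((m+2n)/\eps+1)$ steps. Also, no ascent has more than $q^n$ steps. Summing the resulting tail bound as in Section 2.1 proves the following.

\begin{theorem}
For each $q\ge2$ there is a constant $C_q$ such that the longest ascent of $\Theta$ on $[q]^n$ has expected length at most
$$\phi\,m\,n^{C_q}D^{C_q\log\log n}.$$
In particular, for fixed $q$, FLIP for Max-$q$-Cut and better-response dynamics in network coordination games with $q$ strategies take $\phi n^{O(\log\log n)}$ steps in expectation on every graph. They take $\phi n^{O(1)}$ steps in expectation when all degrees are at most $n^{1/\log\log n}$.
\end{theorem}

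\end{document}
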